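# Nonsurjective primes and heights of genus 2 Jacobians in terms of the conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be the Jacobian of a genus 2 curve over $\mathbb Q$, with conductor $N$ and geometric endomorphism ring $\mathbb Z$. Assume that $A$ is modular and that its ring class twists satisfy the Birch and Swinnerton-Dyer conjecture in rank zero. We prove that the Faltings height of $A$ is at most a fixed power of $N$, which is an effective Shafarevich theorem for these surfaces. The same bound follows for the product of the primes $\ell$ at which the Galois action on $A[\ell]$ is not maximal. The main inputs are the Furusawa–Morimoto formula for Bessel periods, the isogeny theorem, and a construction of twists with small $q$-Selmer group for every prime $q$.

## 1. Introduction

Let $A$ be the Jacobian of a genus 2 curve over $\mathbb Q$, let $N$ be its conductor, and let $h(A)$ be its stable Faltings height. Throughout, $A$ is *typical*, meaning that $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$. A prime $\ell$ is *nonsurjective* if $G_{\mathbb Q}\to \mathrm{GSp}(A[\ell])$ is not onto. By a theorem of Serre there are finitely many such primes.

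For elliptic curves, Kraus [Kr] and Cojocaru [Co] bound the nonsurjective primes polynomially in the conductor. For surfaces, Banwait, Brumer, Kim, Klagsbrun, Mayle, Srinivasan and Vogt [B+], building on Dieulefait [Di], bound their product by $\exp(N^{1/2+\epsilon})$ under GRH. Lombardo [Lo] bounds them polynomially in $h(A)$. To convert that into a bound in terms of $N$, one needs an effective form of the Shafarevich conjecture.

Effective height bounds are known for abelian varieties of $\mathrm{GL}_2$-type, through modular parametrizations [MP, vK1, Al]. No such parametrization is available for typical surfaces. Von Känel's bound for hyperelliptic curves [vK2] depends on all the bad primes of the curve, and $N$ does not see those where the curve reduces to a union of two elliptic curves. Alpöge and Lawrence [AL] give an algorithm that terminates under the Hodge, Tate and Fontaine–Mazur conjectures, with no a priori bound.

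We obtain a polynomial bound under the following two hypotheses.

**(Mod)** There is a cusp form $F$ of weight 2 for the paramodular group $K(N)$, generating a cuspidal representation $\pi$ of $\mathrm{PGSp}_4(\mathbb A)$ whose local parameters are those of $A$.

**(BSD)** If $B$ is the twist of $A$ by a ring class character of an imaginary quadratic field $K$ (see §2.2), then $B(K)$ is finite if and only if $L(B,1)\ne0$. In that case $\mathrm{Sha}(B)$ is finite and $L(B,1)$ is given by the Birch and Swinnerton-Dyer formula.

**Theorem 1.1.** *Let $A/\mathbb Q$ be a typical genus 2 Jacobian of conductor $N$ satisfying* (Mod) *and* (BSD). *Then*

1. $h(A)\ll N^C$;
2. $\displaystyle\prod_{\ell\text{ nonsurjective}}\ell\ll N^C$.

*Here $C$ and the implied constants are absolute and effectively computable.*

By the comparison of heights in [Pa], part (1) bounds the logarithmic height of the Igusa invariants of the curve by a power of $N$. The curves in question therefore lie in an explicit finite set for each $N$.

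The Hecke eigenvalues of $F$ are rational, so we may scale $F$ to have coprime integer Fourier coefficients. Let $\|F\|$ be its Petersson norm for the invariant probability measure. Theorem 1.1 comes from the next inequality, which replaces the relation between the height and the modular degree of an elliptic curve.

**Theorem 1.2.** *Under the same hypotheses, $h(A)\le\log\|F\|+O(\log^3N)$.*

It is well known that the Birch and Swinnerton-Dyer formula ties the height to the order of $\mathrm{Sha}$ [GS, Hi]. The difficulty is to bound $\mathrm{Sha}$ for a single twist without knowing the height. By Furusawa and Morimoto [FM], ratios of twisted central values are given by sums of Fourier coefficients of $F$, and the unknown period cancels from these ratios. So if $h(A)$ were much larger than $\log\|F\|$, the orders of $\mathrm{Sha}$ for all the twists would have a large common factor. We exclude this one prime $q$ at a time (Theorem 5.1). The nonsurjective primes $q$ must be included, and we show that their total cost is logarithmic in $h(A)$.

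The proof of Theorem 5.1 draws on several known ideas: lowering Selmer ranks by twisting [MR], Selmer groups as intersections of Lagrangians [PR], leading terms in group rings [MT], and patching [TW]. Kriz and Nordentoft [KN] patch $L$-values of twists in a similar way.

*Remark 1.* Our results are conditional. Hypothesis (Mod) is the paramodular conjecture of Brumer and Kramer [BK], proved for a positive proportion of genus 2 curves by Boxer, Calegari, Gee and Pilloni [BCGP]. A preprint on the Birch and Swinnerton-Dyer conjecture for abelian varieties over number fields has just appeared [OA]. We have not examined it, and we keep (BSD) as a hypothesis. We do not settle the question in [B+] of a bound independent of $N$.

### Outline of this paper

Section 2 collects facts about twists and isogenies. Section 3 bounds $\|F\|$. Section 4 relates central values to Fourier coefficients. Section 5 constructs the twists with small Selmer group. Section 6 proves Theorems 1.1 and 1.2.

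## 2. Preliminaries

### 2.1. Notation

The letter $C$ denotes an absolute effective constant that may change from line to line. Put $H=\max(2,h(A))$. The valuation $v_q$ satisfies $v_q(q)=1$. We extend it to $\overline{\mathbb Q}_q$, and to positive real numbers some power of which is rational.

### 2.2. Ring class twists

Let $K$ be imaginary quadratic, of discriminant $D$. A *ring class character* is a finite order character $\chi$ of $G_K$ that is trivial on $\mathbb A_{\mathbb Q}^\times$. Conjugation by $\mathrm{Gal}(K/\mathbb Q)$ inverts it. Let $d=d(\chi)=[\mathbb Q(\chi):\mathbb Q]$. The twist $A_\chi=A\otimes\mathbb Z[\chi]$ is an abelian variety over $K$ of dimension $2d$, with $L$-function $\prod_\sigma L(A/K,\chi^\sigma,s)$. Put
$$\mathcal L(\chi)=|L(A_\chi,1)|^{1/d},\qquad Z(\chi)=\left(\frac{|\mathrm{Sha}(A_\chi)|\prod_vc_v(A_\chi)}{|A_\chi(K)|\,|A_\chi^\vee(K)|}\right)^{1/d}.$$

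Up to a normalizing constant, the logarithm of the period of $A_\chi$ is minus the Arakelov degree of its Néron differentials. This degree is $2d\,h(A)$ plus local terms that measure the failure of semistability. When $A_\chi(K)$ is finite, (BSD) therefore reads
$$\mathcal L(\chi)=c_0\,|D|^{-1}e^{-2h(A)}\,Z(\chi)\prod_v(\mathrm Nv)^{-\gamma_v(\chi)}.\tag{2.1}$$
Here $c_0$ is absolute, and the $\gamma_v(\chi)$ are nonnegative rational numbers that vanish at places of good reduction.

Over $K_v$, the variety $A_\chi$ is a power of $A\otimes\mathbb Z[\chi_v]$. Hence $\gamma_v(\chi)$ and $c_v(A_\chi)^{1/d}$ depend only on the local character $\chi_v$.

**Lemma 2.1.** *If $\chi$ has order $\ll N^C$, then $\log c_v(A_\chi)^{1/d}\ll\log N\log(NH)$ for every $v$.*

*Proof.* Let $L/K$ be cut out by $\chi$ and $A[15]$, and let $e=[L:K]$. Then $A_L$ is semistable, $e\ll N^C$, and $e/d\ll\log N$. Multiplication by $e$ on $A_\chi$ factors through $\mathrm{Res}_{L/K}A_L$. Therefore
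$$c_v(A_\chi)\le|A_\chi(K_v)/e|\prod_{w|v}c_w(A_L)\le e^{8d}\prod_{w|v}c_w(A_L).$$
Let $\delta_w$ be the number of nodes at $w$ in the minimal regular model of the curve over $L$. Counting spanning trees gives $c_w(A_L)\le\max(1,\delta_w)^2$. The formula for the Faltings height in genus 2 [BMM] gives $\delta_w\ll eH$. There are at most $e$ places $w\mid v$, and the lemma follows. ∎

### 2.3. A consequence of the isogeny theorem

The isogeny theorem [MW, GR] says that if $B'$ is isogenous to $B$ over a number field $E$, then some $E$-isogeny $B\to B'$ has degree $\ll([E:\mathbb Q]\max(2,h(B)))^\kappa$. The constants are effective and depend only on $\dim B$.

**Lemma 2.2.** *For every number field $E$ there is a positive integer $M_E\ll([E:\mathbb Q]H)^C$ such that, for all primes $q$, the $\mathbb Z_q$-algebra $R_q$ generated by the image of $G_E$ contains $M_E\operatorname{End}(T_qA)$.*

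*Proof.* By Faltings, $R_q$ is a Galois-stable lattice in $\operatorname{End}(T_qA)\cong T_q(A^4)$, with equality for almost all $q$. These lattices define a variety $B'$ isogenous to $A^4$. An isogeny $A^4\to B'$ of degree $M_E$ gives $u\in\mathrm M_4(\mathbb Q)$ such that $\operatorname{End}(T_qA)u\subset R_q$ with index dividing $M_E$. This left ideal contains the scalar $M_E$, and so it contains $M_E\operatorname{End}(T_qA)$. ∎

## 3. Bounding the paramodular newform

**Proposition 3.1.** *We have $\log\|F\|\le CN^C$. Moreover, $F$ has a nonzero Fourier coefficient $a(\xi)$ with $\operatorname{tr}\xi\ll N^C$.*

*Proof.* Let $n=2N$ and let $\Gamma$ be Igusa's group $\Gamma(n^2,2n^2)$. It lies in $K(N)$ and is normal in $\mathrm{Sp}_4(\mathbb Z)$, of index $\ll N^C$. We use two classical estimates.

(a) A nonzero form of weight $k$ on $\Gamma$ has a nonzero coefficient of trace $\ll kN^C$. This follows from the level one case by taking the norm, and it proves the second assertion.

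(b) For a cusp form $G$ of weight 2 on $\Gamma$, the supremum of $\det(Y)|G|$ is $\ll N^C$ times the largest coefficient of trace $\ll\log N$ of the translates $G|\gamma$, $\gamma\in\mathrm{Sp}_4(\mathbb Z)$. Indeed, some translate attains the supremum at a point $X+iY$ of Siegel's fundamental domain. Estimating its coefficients by integrals at height $Y/2$ shows that the terms of trace greater than $C\log N$ contribute at most half the supremum.

Consider the products $\theta_a\theta_b$ of theta constants with characteristics in $n^{-1}\mathbb Z^4$. By [Ig1] and [Ig2, Ch. V]:

- they are forms of weight one on $\Gamma$, with coefficients in $\mathbb Z[\zeta]$, where $\zeta=\zeta_{8n^2}$;
- $\mathrm{Sp}_4(\mathbb Z)$ permutes them up to roots of unity;
- they map $\Gamma\backslash\mathfrak H_2$ injectively to projective space;
- those with half-integral characteristics generate the ring of forms on $\Gamma(4,8)$.

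Call a form *small* if it is a polynomial in these products over $\mathbb Z[\zeta]$, of degree $\ll N^C$, whose coefficients and their conjugates are at most $\exp(CN^C)$ in absolute value.

Let $u$ be a linear combination of the $\theta_a\theta_b$. Put $\Theta_u=\prod_{\gamma\ne1}(u-u|\gamma)$, where $\gamma$ runs over $\Gamma(4,8)/\Gamma$. For $G\in M_2(\Gamma)$, the polynomial
$$\sum_\gamma(G|\gamma)\prod_{\delta\ne\gamma}(x-u|\delta)$$
has coefficients of level $\Gamma(4,8)$. Setting $x=u$ shows that $G\Theta_u$ is a polynomial in the $\theta_a\theta_b$.

The group $\Gamma(4,8)/\Gamma$ acts freely on $\Gamma\backslash\mathfrak H_2$. So the $u$ for which $\Theta_u$ vanishes at a given point lie in $\ll N^C$ hyperplanes. Choose a small $u$ with $\Theta_u\neq0$. Its divisor has $\ll N^C$ components, so we can choose a small $u'$ such that $\Theta_{u'}$ vanishes on none of them. By Hartogs' theorem, $M_2(\Gamma)$ consists exactly of the quotients $P/\Theta_u$, where $P,P'$ are polynomials of the appropriate weight with
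$$P\Theta_{u'}=P'\Theta_u.$$
Write $P$ and $P'$ in a basis of monomials. By (a), this is a linear system whose size and logarithmic height are $\ll N^C$. By Cramer's rule, $M_2(\Gamma)$ has a basis $P_i/\Theta_u$ with each $P_i$ small. Long division shows that the coefficients of trace $\ll N^C$ of these forms, and of their translates, have logarithmic height $\ll N^C$.

We now cut out the line $\mathbb CF$ by linear conditions on these coefficients. The group $K(N)$ is generated by its intersection with $\mathrm{Sp}_4(\mathbb Z)$ and one translation. So by (a), invariance under $K(N)$ and cuspidality amount to $\ll N^C$ conditions of this kind.

The eigenforms in $S_2(K(N))$ are either Gritsenko lifts, which are not tempered, or have cuspidal transfer to $\mathrm{GL}_4$ of conductor dividing $N$. The newforms occur with multiplicity one [Sc]. By effective multiplicity one for $\mathrm{GL}_4$ [Br], the Hecke eigenvalues at good primes $p\ll N^C$ single out $\mathbb CF$. A second use of Cramer's rule gives $\kappa\in\mathbb Q(\zeta)^\times$ such that $\kappa F\Theta_u$ is small.

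Let $\theta$ be the leading coefficient of $\Theta_u$. Since $F$ is primitive, Gauss's lemma shows that $\kappa\theta$ is an algebraic integer. The number $\kappa\theta a(\xi)$ has logarithmic height $\ll N^C$. Taking its norm gives $\log|a(\xi)|\ll N^C$. Hence $\kappa$ has logarithmic height $\ll N^C$, and (b) completes the proof. ∎

## 4. Comparing central values

Fix $\xi$ as in Proposition 3.1. Put $K=\mathbb Q(\sqrt{-\det\xi})$ and $c=2N\det(2\xi)$. Let $S$ be the set of primes dividing $c$, so that $|S|\ll\log N$.

Given a ring class character $\chi_0$ of conductor dividing $c$, call a ring class character $\chi$ *admissible* if $\chi/\chi_0$ is locally trivial at every place above $S$ and its conductor $f$ is a squarefree product of primes split in $K$.

**Proposition 4.1.** *There is a choice of $\chi_0$, and an algebraic integer $b(\chi)\in\mathbb Z[\chi]$ for each admissible $\chi$, such that the numbers $B(\chi)=|\mathrm{Norm}\,b(\chi)|^{1/d(\chi)}$ satisfy*

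1. $0<B(\chi_0)^2\ll N^C\|F\|^2\mathcal L(\chi_0)$;
2. $B(\chi)^2\mathcal L(\chi_0)=f^2B(\chi_0)^2\mathcal L(\chi)$.

### 4.1. Bessel periods

Let $U\cong\mathrm{Sym}_2$ be the unipotent radical of the Siegel parabolic, with the character $e_\xi$ defined by $\xi$. Let $T\cong K^\times/\mathbb Q^\times$ be the connected stabilizer of $e_\xi$ in the Levi subgroup. For $\varphi\in\pi$, let $\mathcal B(\varphi,\chi)$ be the integral of $\varphi(tu)\chi(t)^{-1}e_\xi(u)^{-1}$ over $TU(\mathbb Q)\backslash TU(\mathbb A)$.

By (Mod), $\pi$ is tempered. Let $\varphi=\otimes\varphi_v$, and let $S'$ be a finite set of places containing $2$ and $\infty$, outside which all data are unramified. The theorem of Furusawa and Morimoto [FM, Theorem 1.2], conjectured by Liu [Li], states that
$$\frac{|\mathcal B(\varphi,\chi)|^2}{\|\varphi\|^2}=c_\xi\,\frac{\zeta^{S'}(2)\,\zeta^{S'}(4)\,L^{S'}(A/K,\chi,1)}{L^{S'}(1,\pi,\mathrm{Ad})\,L^{S'}(1,\eta_K)}\prod_{v\in S'}\alpha_v(\varphi_v,\chi_v).\tag{4.1}$$
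Here $\eta_K$ is the quadratic character of $K$. The factor $\alpha_v$ is the regularized integral over $TU(\mathbb Q_v)$ of
$$\frac{\langle\pi(tu)\varphi_v,\varphi_v\rangle}{\langle\varphi_v,\varphi_v\rangle}\,\chi_v(t)^{-1}e_\xi(u)^{-1}.$$
At a finite place, the integral over $U$ is the limit of the integrals over compact open subgroups. We give $U(\mathbb Z_p)$ and the image of $(\mathcal O_K\otimes\mathbb Z_p)^\times$ volume one. The constant $c_\xi$ is then independent of $\chi$ and $\varphi$, and $c_\xi\ll N^C$.

Our vectors $\varphi_p$ are fixed by $\mathrm{diag}(a,a,1,1)$ for $a\in\mathbb Z_p^\times$. Averaging over $a$ restricts the integral over $U$ to
$$U_1=\{u:|\operatorname{tr}\xi u|_p\le p\}.$$

### 4.2. The local integrals

**Lemma 4.2.** *The integral over $TU_1$ converges absolutely. For the paramodular vector and any unitary $\chi_p$, it is $\ll p^{C(1+v_p(c))}$.*

*Proof.* By [CHH], the normalized matrix coefficient is at most $\Xi$ times the dimension of the span of the $\mathrm{GSp}_4(\mathbb Z_p)$-translates of the vector, where $\Xi$ is Harish-Chandra's function. For the paramodular vector this dimension is at most $p^{Cv_p(N)}$. Macdonald's formula gives $\Xi(g)\ll\|g\|^{-5/4}$ uniformly in $p$, where $\|g\|$ is the norm in the five-dimensional representation.

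Conjugating in the Levi subgroup, we may assume that $\xi$ is the norm form of $\mathcal O_K\otimes\mathbb Z_p$. We may also replace $U_1$ by the plane $U_0=\{\operatorname{tr}\xi u=0\}$. These two steps cost a factor $p^{C(1+v_p(c))}$.

If $p$ is not split, then $T$ is compact, $\det$ is anisotropic on $U_0$, and $\|u\|\ge\max(1,|\det u|)$. So the integral is $\ll p^C$.

If $p$ is split, there are coordinates $t,x,y$ on $TU_0$ in which $\|tu\|=\max(1,|x|)\max(|t|,|y|)$ for $|t|\ge1$, and symmetrically for $|t|\le1$. The integral over $x,y$ is then $\ll\max(|t|,|t|^{-1})^{-1/4}$. Its integral over $t$ is bounded. ∎

Now let $r\notin S$ be split in $K$. Choose a $\mathbb Z_r$-basis in which the last diagonal entry of $\xi$ is a unit, and put
$$h(l,m)=\mathrm{diag}(r^{l+2m},r^{l+m},1,r^m),\qquad h_r=h(0,1).$$

**Lemma 4.3.** *If $\varphi_r$ is spherical and $\chi_r$ has conductor $r$, then*
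$$\alpha_r(\pi(h_r)\varphi_r,\chi_r)=\frac1{r^3(r-1)}\cdot\frac{\zeta_r(2)\zeta_r(4)}{L(1,\pi_r,\mathrm{Ad})}.$$

*Proof.* We use an orthogonality argument like that of [KST]. Let $\pi_r$ vary over the tempered spherical representations, with Satake parameter $s\in\mathrm{USp}_4$ and spherical function $\omega_s$. Define
$$\beta_s(l,m)=r^{3l/2+2(m-1)}\int_{TU_1}\omega_s\big(h_r^{-1}tu\,h(l,m)\big)\chi_r(t)^{-1}e_\xi(u)^{-1}\,dt\,du.$$
This is continuous in $s$, because $|\omega_s|\le\Xi$. We want $\beta_s(0,1)$.

The integral is a spherical Bessel function evaluated at $h(l,m)$. Since $\chi_r$ is ramified, it vanishes if $l<0$ or $m=0$. For $l\ge0$ and $m\ge1$, the Hecke relations of Andrianov and Sugano [Su] give
$$\operatorname{tr}(s)\beta_s(l,m)=\beta_s(l+1,m)+\beta_s(l-1,m)+\beta_s(l-1,m+1)+\beta_s(l+1,m-1),$$
$$\sum_{l\ge0}\beta_s(l,1)y^l=\frac{\beta_s(0,1)}{\det(1-sy)}.$$
The first relation is Pieri's rule for $\mathrm{Sp}_4$, and the second is the generating series of the symmetric powers. Hence $\beta_s(l,m)$ is $\beta_s(0,1)$ times the irreducible character of highest weight $(l+m-1,m-1)$.

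The Plancherel measure is $L(1,\pi_r,\mathrm{Ad})\zeta_r(2)^{-1}\zeta_r(4)^{-1}ds$, where $ds$ is Haar measure on $\mathrm{USp}_4$. Integrating $\omega_s$ against it gives the indicator function of $\mathrm{PGSp}_4(\mathbb Z_r)$. The $h(l,m)$ lie in distinct double cosets for $TU$ and $\mathrm{PGSp}_4(\mathbb Z_r)$. So the Plancherel integral of $\beta_s(l,m)$ is zero unless $(l,m)=(0,1)$. In that case it is the volume of $TU\cap h_r\mathrm{PGSp}_4(\mathbb Z_r)h_r^{-1}$, which is $r^{-3}(r-1)^{-1}$.

Thus $\beta_s(0,1)L(1,\pi_r,\mathrm{Ad})\zeta_r(2)^{-1}\zeta_r(4)^{-1}$ is orthogonal to every nontrivial irreducible character. It is therefore constant, equal to this volume. ∎

### 4.3. Proof of Proposition 4.1

Let $\varphi$ be the adelic form attached to $F$, translated at infinity by the Levi element that takes $\xi$ to the identity matrix. Let $\varphi^f$ be its translate by $\prod_{r|f}h_r$, and let $\mathrm{Cl}(cf)$ be the ring class group of conductor $cf$.

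The $e_\xi$-coefficient of $\varphi^f$ at $t\in T(\mathbb A)$ depends only on the class of $t$ in $\mathrm{Cl}(cf)$. By strong approximation in the Levi subgroup, it equals $e^{-4\pi}(\det\xi)^{-1}f^{-2}a_t$, where $a_t\in\mathbb Z$ is a Fourier coefficient of $F$. Put
$$b(\chi)=\sum_{t\in\mathrm{Cl}(cf)}\chi(t)^{-1}a_t.$$
Then $b(\chi^\sigma)=b(\chi)^\sigma$. Up to an absolute constant,
$$\mathcal B(\varphi^f,\chi)=\frac{b(\chi)}{\det\xi\cdot|\mathrm{Cl}(c)|\cdot f^2\prod_{r|f}(r-1)}.\tag{4.2}$$
When $f=1$ we have $a_1=a(\xi)\ne0$. So we can choose $\chi_0$ with $b(\chi_0)\ne0$.

For (1), apply (4.1) with $S'=S\cup\{\infty\}$. The factor $\alpha_\infty$ is an absolute constant times a fixed power of $\det\xi$. The other $\alpha_v$ have product $\ll N^C$ by Lemma 4.2.

Let $\Pi$ be the transfer of $\pi$ to $\mathrm{GL}_4$. Then
$$L(s,\Pi\times\Pi)=\zeta(s)L(s,\pi,\mathrm{std})L(s,\pi,\mathrm{Ad}).$$
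The residue of the left side at $1$ is $\gg N^{-C}$ by [Br], and $L(1,\pi,\mathrm{std})\ll N^C$ by convexity. Hence $L(1,\pi,\mathrm{Ad})\gg N^{-C}$. We obtain
$$|b(\chi_0^\sigma)|^2\ll N^C\|F\|^2\,|L(A/K,\chi_0^\sigma,1)|$$
for every $\sigma$, and (1) follows.

For (2), compare (4.1) for $(\varphi^f,\chi)$ with (4.1) for $(\varphi,\chi_0)$. The local data at $S\cup\{\infty\}$ are the same. By Lemma 4.3, each prime $r\mid f$ multiplies the ratio $|\mathcal B|^2/L(A/K,\chi,1)$ by
$$r^{-3}(r-1)^{-1}L_r(1,\eta_K)=r^{-2}(r-1)^{-2}.$$
Together with (4.2), this gives
$$|b(\chi)|^2L(A/K,\chi_0,1)=f^2|b(\chi_0)|^2L(A/K,\chi,1).$$
The same identity holds for every conjugate pair $(\chi^\sigma,\chi_0^\sigma)$. Take the geometric mean. ∎

## 5. Finding a twist with small Selmer group

By Proposition 4.1(1) and (BSD), the groups $A_{\chi_0}(K)$ and $\mathrm{Sha}(A_{\chi_0})$ are finite. Let $M=M_K$ be as in Lemma 2.2.

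**Theorem 5.1.** *Let $q$ be any prime and let $\epsilon>0$. There is an admissible $\chi$ with $q\nmid f$ such that $A_\chi(K)$ is finite and*
$$\frac1{d(\chi)}\,v_q\Big(|\mathrm{Sha}(A_\chi)|\prod_{v\nmid c}c_v(A_\chi)\Big)\le16(|S|+3)\,v_q(M)+\epsilon.$$

We first make a twist of order prime to $q$, which removes all Galois invariants. We then bound a Selmer group whose local conditions depend on indeterminates. Finally we specialize the indeterminates to a character of $q$-power order. No bound on the conductor of $\chi$ is needed.

### 5.1. A first twist

**Lemma 5.2.** *There is a prime $p_1>|\mathrm{GL}_4(\mathbb F_q)|\operatorname{ord}(\chi_0)$, and a ring class character $\psi_1$ of order $p_1$ and prime conductor $r_1\ne q$, such that $\chi_1=\chi_0\psi_1$ is admissible and $A_{\chi_1}(K)$ is finite.*

*Proof.* Take $p_1$ so large that it is a surjective prime and the $p_1$-Selmer group of $A_{\chi_0}$ vanishes. Let $S_1=S\cup\{q,p_1\}$.

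Consider the extension of $K$ cut out by $\chi_0$, $\mu_{p_1}$ and the classes in $H^1(G_{K,S_1},\mu_{p_1})$. It is solvable over $\mathbb Q$, and $\mathrm{Sp}_4(\mathbb F_{p_1})$ is perfect. So some prime $r_1\notin S_1$ splits completely in it and has Frobenius $-1$ on $A[p_1]$.

By Poitou–Tate duality there is a character $\nu$ of order $p_1$ that is locally trivial above $S_1$ and ramified at exactly one place, which lies above $r_1$. Let $\psi_1$ be the quotient of $\nu$ by its conjugate under $\mathrm{Gal}(K/\mathbb Q)$.

We have $A_{\chi_1}[1-\zeta_{p_1}]\cong A_{\chi_0}[p_1]$. The two Kummer conditions on this module agree away from $r_1$, and its local cohomology vanishes above $r_1$. So the $(1-\zeta_{p_1})$-Selmer group of $A_{\chi_1}$ is zero. ∎

Put $\Sigma=S\cup\{q,r_1\}$. Fix $z$ in a pro-$p_1$ subgroup of an inertia group above $r_1$, with $\psi_1(z)\ne1$. It acts trivially on $A[q^\infty]$ and on every $q$-extension of $K$, and $\chi_0(z)=1$.

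Call a place $v\nmid\Sigma$ of $K$ *silent* if $\mathrm Nv\equiv1\bmod q$ and $\psi_1(\mathrm{Frob}_v)\ne1$. By the size of $p_1$, such a Frobenius fixes no nonzero vector of $A_{\chi_1}[q]$ or of its dual. So all the local cohomology of this module vanishes at $v$.

### 5.2. Generic local conditions

Let $O$ be the completion of $\mathbb Z[\chi_1]$ at a prime above $q$, with uniformizer $\varpi$. We treat the finitely many choices of $O$ simultaneously. Put
$$\mathcal T=\mathrm{Ind}_K^{\mathbb Q}\big(T_qA\otimes O(\chi_1)\big).$$
After an unramified extension of $O$, we may assume that the constituents of $\mathcal T/\varpi$ are absolutely irreducible.

The module $\mathcal T$ has rank 8. The Weil pairing and the symmetric form on $\mathrm{Ind}\,\chi_1$ give a perfect alternating pairing $\mathcal T\times\mathcal T\to O(1)$. The Kummer conditions on each $\mathcal T/\varpi^j$ are self-dual for it. The element $z$ separates the two summands of $\mathcal T|_{G_K}$, so Lemma 2.2 gives
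$$M\operatorname{End}_O(\mathcal T)\subset\text{the image of }O[G_{\mathbb Q}].\tag{5.1}$$

By (BSD), $\mathrm{Sha}(A_{\chi_1})$ is finite. Fix $m>1+v_q(M^2|\mathrm{Sha}(A_{\chi_1})|)$. For $n>m$, let $L_n$ be the extension of $K$ cut out by $A[q^n]$ and $\chi_1$.

Let $Y$ be a subquotient of $\mathcal T/q^m$, with local conditions at $\Sigma\cup\{\infty\}$. Let $Y^*$ be its Cartier dual, with the dual conditions. The element $z$ generates a normal subgroup of $\mathrm{Gal}(L_n/\mathbb Q)$ of order $p_1$ with no invariants on $Y$. Hence
$$H^0(\mathbb Q,Y)=0,\qquad H^1(\mathbb Q,Y)\hookrightarrow\operatorname{Hom}(G_{L_n},Y).\tag{5.2}$$

Let $Q$ be a finite set of primes outside $\Sigma$ that split completely in $L_n$. For $r\in Q$, a class $x\in H^1(\mathbb Q_r,Y)$ is determined by its values on a Frobenius element $\phi_r$ and a generator $\tau_r$ of tame inertia. For a suitable $\tau_r$, the local Tate pairing is
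$$\langle x(\phi_r),y(\tau_r)\rangle-\langle x(\tau_r),y(\phi_r)\rangle.\tag{5.3}$$

Let $\mathrm{Sel}^Q(Y)$ be the Selmer group with no condition at $Q$, unramified outside $\Sigma\cup Q$. Let $R$ be the localization of the polynomial ring $O[\lambda_r:r\in Q]$ at $(\varpi)$. It is a discrete valuation ring. Define
$$\mathrm{Sel}_Q(Y)=\{x\in\mathrm{Sel}^Q(Y)\otimes R:\ x(\tau_r)=\lambda_r\,x(\phi_r)\text{ for all }r\in Q\}.$$
By (5.3), these conditions on $Y$ and $Y^*$ are dual to each other.

**Lemma 5.3.** *Adding a prime to $Q$ never increases the length of $\mathrm{Sel}_Q(Y)$. Some prime decreases the length if there are $x\in\mathrm{Sel}_Q(Y)$, $y\in\mathrm{Sel}_Q(Y^*)$ and $\sigma\in G_{L_n}$ with $\langle x(\sigma),y(\sigma)\rangle\ne0$.*

*Proof.* Let $r$ be the new prime and put $\lambda=\lambda_r$. Let $\mathcal N\subset\mathrm{Sel}^{Q\cup\{r\}}(Y)\otimes R[[\lambda]]$ be the module defined by all the local conditions. It has no $\lambda$-torsion. So the new length, which is that of $\mathcal N[1/\lambda]$, equals the length of $\mathcal N/\lambda\mathcal N$. Taking constant terms embeds $\mathcal N/\lambda\mathcal N$ in $\mathrm{Sel}_Q(Y)$. This proves the first claim.

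For $\tilde x\in\mathcal N$ and $y\in\mathrm{Sel}_Q(Y^*)$, global reciprocity and (5.3) give
$$0=\langle\tilde x(\tau_r),y(\phi_r)\rangle=\lambda\langle\tilde x(\phi_r),y(\phi_r)\rangle.$$
By Chebotarev's theorem, we can choose $r$ so that $\phi_r$ and $\sigma$ agree on $\mathrm{Sel}^Q(Y)$ and $\mathrm{Sel}^Q(Y^*)$. Then $x$ is not a constant term. ∎

**Proposition 5.4.** *There is a nonempty $Q$, of size bounded independently of $n$, such that the following hold for every $O$, with the Kummer conditions at $\Sigma$.*

1. *$\mathrm{Sel}^Q(\mathcal T/q^m)$ is free over $O/q^m$, of rank $g=8|Q|$.*
2. *The number $\mu=v_q(\varpi)\cdot\operatorname{length}\mathrm{Sel}_Q(\mathcal T/q^m)$ satisfies $\mu<m-1$ and $\mu\le16(|S|+3)v_q(M)$.*

*Proof.* By (5.2), we can first choose primes so that no nonzero Selmer class of $\mathcal T/\varpi$ vanishes at all of them. We then consider a finite list of modules $Y$:

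- the constituents of $\mathcal T/\varpi$, with no condition at $\Sigma\cup\{\infty\}$;
- the module $\mathcal T/\varpi M^2$, with the Kummer conditions.

Keep adding primes as long as the length of some $\mathrm{Sel}_Q(Y)$ can be decreased. The number of steps is bounded independently of $n$. At the end, Lemma 5.3 gives, for each $Y$ on the list,
$$\langle x(\sigma),y(\sigma)\rangle=0\quad\text{for all }x\in\mathrm{Sel}_Q(Y),\ y\in\mathrm{Sel}_Q(Y^*),\ \sigma\in G_{L_n}.\tag{5.4}$$
The pairs $(x(\sigma),y(\sigma))$ form an additive group. Hence the quadratic form $(a,b)\mapsto\langle a,b\rangle$ vanishes on their $R$-span $P(x,y)$, which is stable under $G_{\mathbb Q}$.

*Freeness.* By the first choice of primes, $\mathrm{Sel}^Q(\mathcal T/\varpi^j)$ injects into $\bigoplus_{r\in Q}H^1(\mathbb Q_r,\mathcal T/\varpi^j)$ whenever $\varpi^j\mid q^m$. By Poitou–Tate duality its image is its own orthogonal complement, so it has length $gj$. Thus $\mathrm{Sel}^Q(\mathcal T/q^m)$ has $\varpi$-torsion of dimension $g$ and the length of a free module of rank $g$. This proves (1). The bound $\mu<m-1$ holds for $Q=\emptyset$ by the choice of $m$, and it persists by Lemma 5.3.

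*The number of generators.* Let $Y$ be a constituent. Suppose that $\dim\mathrm{Sel}_Q(Y)\ge2$ and $0\ne y\in\mathrm{Sel}_Q(Y^*)$. Choose $x\ne0$ in $\mathrm{Sel}_Q(Y)$ that is not carried to $y$ by any isomorphism $Y\otimes R\cong Y^*\otimes R$. By (5.2) and absolute irreducibility, $P(x,y)$ is all of $(Y\oplus Y^*)\otimes R$. This contradicts (5.4).

So either $\dim\mathrm{Sel}_Q(Y)\le1$ or $\mathrm{Sel}_Q(Y^*)=0$. The conditions at $Q$ are half-dimensional, so the Poitou–Tate sequence tensored with $R$ gives
$$\dim\mathrm{Sel}_Q(Y)-\dim\mathrm{Sel}_Q(Y^*)=\sum_{v\in\Sigma\cup\{\infty\}}\big(h^1(\mathbb Q_v,Y)-h^0(\mathbb Q_v,Y)\big)\le(|\Sigma|+1)\dim Y.$$
In both cases $\dim\mathrm{Sel}_Q(Y)\le(|S|+3)\dim Y$. With no condition at $\Sigma\cup\{\infty\}$, the functor $\mathrm{Sel}_Q$ is left exact. Hence $\dim\mathrm{Sel}_Q(\mathcal T/\varpi)\le8(|S|+3)$. Since $\mathrm{Sel}_Q(\mathcal T/\varpi^j)$ is the $\varpi^j$-torsion of $\mathrm{Sel}_Q(\mathcal T/q^m)$, we have
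$$\mathrm{Sel}_Q(\mathcal T/q^m)\cong\bigoplus_{i=1}^{8(|S|+3)}R/\varpi^{d_i},\qquad d_1\ge d_2\ge\cdots\ge0.$$

*The second elementary divisor.* Suppose that $\varpi^{d_2}\nmid M^2$. Put $Y=\mathcal T/\varpi M^2=Y^*$. Then $\mathrm{Sel}_Q(Y)$ contains two elements $x,y$ that are linearly independent over $R/\varpi M^2$.

The $\operatorname{End}(\mathcal T)$-span of $P(x,y)$ has the form $\mathcal T\otimes J$ with $J\subset(R/\varpi M^2)^2$. If $J$ were proper, a nontrivial combination of $x$ and $y$ would vanish on $G_{L_n}$, contrary to (5.2). So by (5.1), $P(x,y)$ contains $M(Y\oplus Y)\otimes R$. Now (5.4) gives $M^2\equiv0\bmod\varpi M^2$, which is absurd. Therefore $\varpi^{d_2}\mid M^2$.

*Parity.* It remains to show that $d_1=d_2$. Give $V=\bigoplus_{r\in Q}\mathcal T^2$ the split quadratic form $\sum_r\langle a_r,b_r\rangle$, whose bilinear form is (5.3). The image of $\mathrm{Sel}^Q(\mathcal T/q^m)$ in $V/q^m$ is a direct summand of rank $g$, isotropic for the bilinear form. Its reduction modulo $q^{m-1}$ is therefore isotropic for the quadratic form, even if $q=2$. The orthogonal Grassmannian is smooth, so this reduction lifts to a Lagrangian $\Lambda\subset V$.

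Let $V_\lambda\subset V\otimes R$ be the Lagrangian $\{b_r=\lambda_ra_r\}$, and let $V_0=\{b_r=0\}$. Because $\mu<m-1$, the nontrivial elementary divisors of $\Lambda\otimes R\to(V\otimes R)/V_\lambda$ are the nontrivial $\varpi^{d_i}$. In the same way, those of $\Lambda\to V/V_0$ are given by $\mathrm{Sel}_\emptyset(\mathcal T/q^m)$. In particular $\Lambda\cap V_0=0$.

Since $g$ is even, $\Lambda$ lies in the same component of the Grassmannian as $V_0$, and hence as $V_\lambda$. So $\Lambda\otimes R$ and $V_\lambda$ have a common Lagrangian complement, and $\Lambda\otimes R$ is the graph of an alternating form on $V_\lambda$. The elementary divisors of an alternating form occur in pairs. ∎

### 5.3. From generic conditions to characters

*Proof of Theorem 5.1.* For each $n>m$, take $Q$ as in Proposition 5.4.

We first construct anticyclotomic homomorphisms $\eta_i:G_K\to\mathbb Z/q^n$, indexed by $i\in\{0\}\cup Q$. Fix a place above each $r\in Q$. We require that:

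- $\eta_0$ takes the values $(1,0)$ on every pair $(\phi_r,\tau_r)$;
- $\eta_r$ takes the values $(0,1)$ on $(\phi_r,\tau_r)$ and is trivial at the other primes of $Q$;
- each $\eta_i$ is locally trivial above $\Sigma$, and is unramified outside $Q$ and a finite set $Q'$ of split primes lying below silent places.

Choose the places above $Q'$ to split in $K(\mu_{q^n})$, with Frobenius elements that generate the Galois group of the extension of $K(\mu_{q^n})$ cut out by $H^1(G_{K,\Sigma\cup Q},\mu_{q^n})$. Multiplying these elements by powers of $z$, we can make the places silent. A class in that cohomology group which is trivial at $Q'$ then dies over $K(\mu_{q^n})$, so it is locally trivial above $Q$.

By Poitou–Tate duality, any local characters above $Q$, together with the trivial characters above $\Sigma$, come from a global character unramified outside $Q\cup Q'$. Prescribe the required values at the chosen places and zero at their conjugates. Subtracting the conjugate character gives $\eta_i$.

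The $\eta_i$ cut out an extension $K_\Delta/K$ with group $\Delta=(\mathbb Z/q^n)^{|Q|+1}$. Write $O[\Delta]$ as a quotient of $O[[T_i]]$, with $1+T_i$ mapping to the $i$th generator, and let $I=(T_i)$. Put $W=A[q^\infty]\otimes O(\chi_1)$. Let $\mathcal S$ be the Selmer group of $W$ over $K_\Delta$, with no condition above $Q\cup Q'$, and let $X$ be its Pontryagin dual.

We have $W(K_\Delta)=0$, the places above $\Sigma$ split completely in $K_\Delta$, and the places above $Q'$ are silent. Hence $\mathcal S^\Delta[q^m]=\mathrm{Sel}^Q(\mathcal T/q^m)$. By Proposition 5.4(1) and Nakayama's lemma, $X$ has $g$ generators.

Let $y\in\mathcal S$ be killed by $(q^m,I^2)$. By Shapiro's lemma, $y$ is a class with coefficients in $\operatorname{Hom}(\mathbb Z[\Delta]/I^2,W[q^m])$. This module is an extension of $\operatorname{Hom}(\Delta,W[q^m])$ by $W[q^m]$, and the connecting map is cup product. Therefore
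$$\sum_i\eta_i\cup T_iy=0\quad\text{in }H^2(K,W[q^m]).$$
Localizing at the $2|Q|$ places above $Q$ and dualizing gives $g$ relations among the generators of $X$. Modulo $(q^m,I^2)$, and up to transposition and units, their matrix is that of
$$\mathrm{Sel}^Q(\mathcal T/q^m)\to\bigoplus_{r\in Q}(\mathcal T/q^m)[T_i],\qquad x\mapsto\big(T_0\,x(\tau_r)-T_r\,x(\phi_r)\big)_r.$$
With $\lambda_r=T_r/T_0$, the kernel of this map is $\mathrm{Sel}_Q(\mathcal T/q^m)$. So its determinant is a form of degree $g$ with a coefficient of valuation $\mu$. Thus the Fitting ideal of $X$ contains the image of a series $\theta_n\in O[[T_i]]$ that has a coefficient of degree $g$ and valuation at most
$$\mu_0=16(|S|+3)v_q(M).$$

Now let $n\to\infty$. By compactness, along a subsequence $|Q|$ is constant and $\theta_n$ converges to a series $\theta$, for every $O$. The limit also has a coefficient of valuation at most $\mu_0$.

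Among the monomials of $\theta$ whose coefficient has least valuation, take the lexicographically first. Let the $\zeta_i$ be $q$-power roots of unity of large and rapidly increasing orders. Then this monomial dominates $\theta(\zeta_i-1)$, and
$$v_q\big(\theta(\zeta_i-1)\big)\le\mu_0+\epsilon/2$$
for every $O$ and all primitive roots of these orders. We also arrange that $8\sum_{r\in Q}v_q(\zeta_r-1)\le\epsilon/2$. For large $n$ in the subsequence, the same bound holds for $\theta_n$, and the $\zeta_i$ define a character $\psi$ of $\Delta$.

Put $\chi=\chi_1\psi$. It is admissible, and $q\nmid f$. At each prime above $q$ of $\mathbb Z[\chi_1,\psi]$, the Selmer group of the twist by $\chi$ injects into an eigenspace of $\mathcal S$, after extension of scalars. The dual of this eigenspace is a specialization of $X$, so its Fitting ideal contains one of the values $\theta_n(\zeta_i-1)$. Averaging over these primes shows that $A_\chi(K)$ is finite and that
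$$v_q(|\mathrm{Sha}(A_\chi)|)\le d(\chi)(\mu_0+\epsilon/2).$$

Finally, the bad places $v\nmid c$ lie above $r_1$, $Q'$ and $Q$. At such a place, the $q$-part of $c_v$ is at most the order of $A_\chi(K_v)[q^\infty]$. This group vanishes above $r_1$ and $Q'$. Above $r\in Q$ it is killed by $\zeta_r-1$. So these Tamagawa numbers contribute at most $8d(\chi)\sum_r v_q(\zeta_r-1)\le d(\chi)\epsilon/2$. ∎

## 6. Bounds on the height and on Serre's open image theorem

*Proof of Theorem 1.2 and Theorem 1.1(1).* Put
$$\tau=\prod_{v|c}c_v(A_{\chi_0})^{1/d(\chi_0)}.$$
By §2.2, this is unchanged when $\chi_0$ is replaced by an admissible character.

Fix a prime $q$ and $\epsilon>0$, and let $\chi$ be as in Theorem 5.1. By (BSD), $\mathcal L(\chi)\ne0$. Apply (2.1) to $\chi$ and to $\chi_0$, and use Proposition 4.1(2). The height and the factors $\gamma_v$ above $S$ cancel, leaving
$$Z(\chi_0)=Z(\chi)\,\frac{B(\chi_0)^2}{B(\chi)^2}\prod_{r|f}r^{a_r},\qquad a_r\in\mathbb Q.$$
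The last product is a $q$-adic unit. Also $v_q(B(\chi))\ge0$, because $b(\chi)$ is an algebraic integer. Letting $\epsilon\to0$ gives
$$v_q(Z(\chi_0))\le v_q\big(\tau\,M^{16(|S|+3)}B(\chi_0)^2\big).$$
This holds for every prime $q$, so
$$Z(\chi_0)\le\tau\,M^{16(|S|+3)}B(\chi_0)^2.$$

Now (2.1) and Proposition 4.1(1) give
$$e^{2h(A)}\ll\frac{Z(\chi_0)}{\mathcal L(\chi_0)}\ll N^C\,\|F\|^2\,\tau\,M^{16(|S|+3)}.$$
By Lemmas 2.1 and 2.2, and since $|S|\ll\log N$,
$$h(A)\le\log\|F\|+O\big(\log^2N\,\log(NH)\big).$$
Proposition 3.1 then yields $H\ll N^C$. Substituting this into the error term proves Theorem 1.2. ∎

*Proof of Theorem 1.1(2).* Let $E$ be the compositum of the quadratic fields unramified outside $N$. Its degree is at most $2^{\omega(N)+1}\le2N$.

Let $\ell>7$ be a nonsurjective prime not dividing $N$. By Dieulefait's classification ([Di]; see [B+, Proposition 2.9 and §3.2]), the module $A[\ell]\otimes\overline{\mathbb F}_\ell$ is reducible over $\mathbb Q$ or over a quadratic field unramified outside $N$. So the image of $G_E$ does not span $\operatorname{End}(A[\ell])$, and $\ell\mid M_E$ by Lemma 2.2. Therefore
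$$\prod_{\ell\text{ nonsurjective}}\ell\le210\,N\,M_E\ll(NH)^C.$$
Part (1) completes the proof. ∎

## References

[Al] L. Alpöge, *Modularity and effective Mordell I*, preprint, 2021.

[AL] L. Alpöge and B. Lawrence, *Conditional algorithmic Mordell*, preprint, 2024.

[B+] B. S. Banwait, A. Brumer, H. J. Kim, Z. Klagsbrun, J. Mayle, P. Srinivasan and I. Vogt, *Computing nonsurjective primes associated to Galois representations of genus 2 curves*, 2023.

[BCGP] G. Boxer, F. Calegari, T. Gee and V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.

[BK] A. Brumer and K. Kramer, *Paramodular abelian varieties of odd conductor*, Trans. Amer. Math. Soc. 366 (2014).

[BMM] J.-B. Bost, J.-F. Mestre and L. Moret-Bailly, *Sur le calcul explicite des « classes de Chern » des surfaces arithmétiques de genre 2*, Astérisque 183 (1990).

[Br] F. Brumley, *Effective multiplicity one on $\mathrm{GL}_N$ and narrow zero-free regions for Rankin–Selberg L-functions*, Amer. J. Math. 128 (2006).

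[CHH] M. Cowling, U. Haagerup and R. Howe, *Almost $L^2$ matrix coefficients*, J. reine angew. Math. 387 (1988).

[Co] A. C. Cojocaru, *On the surjectivity of the Galois representations associated to non-CM elliptic curves*, Canad. Math. Bull. 48 (2005).

[Di] L. Dieulefait, *Explicit determination of the images of the Galois representations attached to abelian surfaces with $\operatorname{End}(A)=\mathbb Z$*, Experiment. Math. 11 (2002).

[FM] M. Furusawa and K. Morimoto, *On the Gross–Prasad conjecture with its refinement for (SO(5), SO(2)) and the generalized Böcherer conjecture*, Compos. Math. 160 (2024).

[GR] É. Gaudron and G. Rémond, *Nouveaux théorèmes d'isogénie*, Mém. Soc. Math. Fr. 176 (2023).

[GS] D. Goldfeld and L. Szpiro, *Bounds for the order of the Tate–Shafarevich group*, Compositio Math. 97 (1995).

[Hi] M. Hindry, *Why is it difficult to compute the Mordell–Weil group?*, in *Diophantine geometry*, Pisa, 2007.

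[Ig1] J.-I. Igusa, *On the graded ring of theta-constants* and *On Siegel modular forms of genus two II*, Amer. J. Math. 86 (1964).

[Ig2] J.-I. Igusa, *Theta functions*, Springer, 1972.

[KN] D. Kriz and A. Nordentoft, *Horizontal p-adic L-functions*, preprint, 2023.

[Kr] A. Kraus, *Une remarque sur les points de torsion des courbes elliptiques*, C. R. Acad. Sci. Paris 321 (1995).

[KST] E. Kowalski, A. Saha and J. Tsimerman, *Local spectral equidistribution for Siegel modular forms and applications*, Compos. Math. 148 (2012).

[Li] Y. Liu, *Refined global Gan–Gross–Prasad conjecture for Bessel periods*, J. reine angew. Math. 717 (2016).

[Lo] D. Lombardo, *Explicit surjectivity of Galois representations for abelian surfaces and $\mathrm{GL}_2$-varieties*, J. Algebra 460 (2016).

[MP] M. R. Murty and H. Pasten, *Modular forms and effective Diophantine approximation*, J. Number Theory 133 (2013).

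[MR] B. Mazur and K. Rubin, *Diophantine stability*, Amer. J. Math. 140 (2018).

[MT] B. Mazur and J. Tate, *Refined conjectures of the "Birch and Swinnerton-Dyer type"*, Duke Math. J. 54 (1987).

[MW] D. Masser and G. Wüstholz, *Factorization estimates for abelian varieties*, Publ. Math. IHÉS 81 (1995).

[OA] OpenAI, *The Birch and Swinnerton-Dyer conjecture for abelian varieties over number fields*, preprint, December 2026, github.com/openai/math.

[Pa] F. Pazuki, *Theta height and Faltings height*, Bull. Soc. Math. France 140 (2012).

[PR] B. Poonen and E. Rains, *Random maximal isotropic subspaces and Selmer groups*, J. Amer. Math. Soc. 25 (2012).

[Sc] R. Schmidt, *Packet structure and paramodular forms*, Trans. Amer. Math. Soc. 370 (2018), and *Paramodular forms in CAP representations of GSp(4)*, Acta Arith. 194 (2020).

[Su] T. Sugano, *On holomorphic cusp forms on quaternion unitary groups of degree 2*, J. Fac. Sci. Univ. Tokyo 31 (1985).

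[TW] R. Taylor and A. Wiles, *Ring-theoretic properties of certain Hecke algebras*, Ann. of Math. 141 (1995).

[vK1] R. von Känel, *The effective Shafarevich conjecture for abelian varieties of $\mathrm{GL}_2$-type*, Forum Math. Sigma 9 (2021).

[vK2] R. von Känel, *An effective proof of the hyperelliptic Shafarevich conjecture*, J. Théor. Nombres Bordeaux 26 (2014).
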